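\documentclass[english]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\expt}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\title{Finite-Length Scaling for Product Reed--Solomon\\
and Reed--Muller Codes over Large Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

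\begin{abstract}
Pfister and Urbanke proved that polar codes built from $q$ by $q$
Reed--Solomon kernels have near-optimal finite-length scaling on the
$q$-ary erasure channel. In this paper, we study classical codes that
come from the same transform, now under maximum-likelihood decoding.
They include $n$-fold products of Reed--Solomon codes and $q$-ary
Reed--Muller codes in $n$ variables whose degree is a fixed fraction of
$q$. For fixed $n\geq2$, blocklength $N=q^{n}$, and dimension $k$, we
prove that $k+O(q^{n-2}\ln^{7}q)$ randomly chosen symbols determine the
codeword on average. In particular, a product of two Reed--Solomon codes
of fixed rates is within $O(\ln^{7}N)$ symbols of an ideal MDS code. It
follows that these codes achieve the channel dispersion for $n\leq3$ and
have scaling exponent $2$ for $n\leq4$.

The result holds over every field and for every choice of evaluation
points, and its proof uses no symmetry. Instead, it uses the fact that
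multiplication by polynomials of low degree increases the dimension of
the code only slightly.
\end{abstract}

\section{Introduction}

On an erasure channel, the performance of a linear code is described by
one random variable. This is the number $\tau$ of randomly chosen
symbols that are needed to determine the codeword. For a code of length
$N$ and dimension $k$, we call $\tau-k$ the \emph{overhead}. An MDS code
has overhead zero. At erasure probability $\epsilon$ and failure
probability $\eta$, it supports the rate
\begin{equation}
R^{*}\triangleq1-\epsilon-\sqrt{\frac{\epsilon(1-\epsilon)}{N}}\,
Q^{-1}(\eta)\label{eq:normal}
\end{equation}
up to $O(1/N)$, where $Q$ is the Gaussian tail function. No code
improves on the $N^{-1/2}$ term~\cite{Strassen,PPV}. A family is said to
achieve the dispersion if it attains~\eqref{eq:normal} up to
$o(N^{-1/2})$, and to have scaling exponent $2$ if its gap to capacity
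is $N^{-1/2+o(1)}$. MDS codes of constant rate exist only for $N=O(q)$,
so it is natural to ask which longer structured codes have these
properties.

Pfister and Urbanke~\cite{PU} showed that the $q$-ary polar codes of
Mori and Tanaka~\cite{Arikan,MT} have gap $O(N^{-1/2+\delta})$ for large
$q$. Large kernels were later shown to give the same exponent on the
binary erasure channel~\cite{FHMV} and on noisy channels~\cite{GRY,WD}.
For classical algebraic codes, the main tool has been symmetry. Doubly
transitive codes achieve capacity on erasure channels, and the general
argument gives a gap of $O(1/\ln N)$~\cite{KKMPSU}. For binary
Reed--Muller (RM) codes, the width of the transition was bounded
in~\cite{HKOPU}, and a gap of $N^{-1/2+o(1)}$ was proved very
recently~\cite{RMBEC}. For product codes, much work concerns maximal
recoverability, which asks that every correctable pattern be corrected
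and can require very large fields~\cite{GHK,KLR}.

The $n$-th Kronecker power of the Reed--Solomon (RS) kernel evaluates
monomials in $n$ variables on a grid of $N=q^{n}$ points. A polar code
keeps the monomials that are reliable under successive cancellation. In
this work, we keep any decreasing set of monomials that lies between two
cubes, and we decode by Gaussian elimination. For fixed $n$, we show
that the expected overhead is $O(q^{n-2}\ln^{7}q)$. Such a bound cannot
come from the minimum distance, because the Plotkin bound forces a
worst-case overhead of order at least $q^{n-1}$ for every $q$-ary code
of this length and rate. As far as we know, scaling exponent $2$ had not
been established for any of these codes.

The bound gives the exact dispersion for $n\leq3$ and the optimal
exponent for $n\leq4$. For $n\geq5$, it gives only the gap
$N^{-2/n+o(1)}$, and we have not been able to reach the optimal
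exponent there.

Several ingredients are borrowed. Lemma~\ref{lem:stable} combines the
footprint bound~\cite{GH} with Harris' inequality~\cite{Harris}, as in
the closure bound of Nie and Wang~\cite{NW}. Products of RM codes were
used to relate errors to erasures in~\cite{ASW}, and the closure of a
random set was used to study rigidity in~\cite{LNPR}. We also use the
polynomial method of~\cite{Dvir}, a Kneser theorem for
codes~\cite{MZ}, a coupling in the style of~\cite{Marton}, and counting
by containers in the style of~\cite{BMS}.

\section{The Sampling Process}

Let $\cC$ be a linear code of dimension $k$ whose coordinates form a set
$\Omega$ of size $N$. For $A\subseteq\Omega$, let $\rk(A)$ be the
dimension of the restriction $\cC|_{A}$. We write
$\nul(A)\triangleq|A|-\rk(A)$, and we call $\rk(A\cup U)-\rk(U)$ the
rank of $A$ over $U$. The closure $\cl(A)$ is the set of coordinates
determined by $A$, and a flat is a set equal to its closure. A set is
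dependent if $\nul(A)>0$, and a circuit is a minimal dependent set. For
$y\in S\subseteq\Omega$, we define
\begin{align*}
G(S) & \triangleq\cl(S)\setminus S,\\
K_{y}(S) & \triangleq\cl(S)\setminus\cl(S-y),\\
\cyc(S) & \triangleq\{y\in S\,|\,y\in\cl(S-y)\}.
\end{align*}
Thus, $\cyc(S)$ is the union of the circuits in $S$.

Let $x_{1},\ldots,x_{N}$ be a uniform random ordering of $\Omega$, let
$S_{t}\triangleq\{x_{1},\ldots,x_{t}\}$, and let $\tau$ be the first $t$
with $\rk(S_{t})=k$. By exchangeability,
$g_{t}\triangleq\Pr(x_{t+1}\in\cl(S_{t}))$ is non-decreasing in $t$ and
\begin{equation}
\expt|G(S_{t})|=(N-t)g_{t},\quad
\expt|\cyc(S_{t})|=tg_{t-1}\leq tg_{t}.\label{eq:exch}
\end{equation}
Also, $\expt\nul(S_{t})=\sum_{s<t}g_{s}$.

\begin{defn}
Let $A_{1},\ldots,A_{n}$ be subsets of size $q$ of a field $\F$ and let
$\Omega=A_{1}\times\cdots\times A_{n}$. A set
$\cD\subseteq\{0,\ldots,q-1\}^{n}$ is \emph{decreasing} if it is closed
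under lowering coordinates. The associated code is spanned by the
evaluations on $\Omega$ of the monomials with exponents in $\cD$. It has
dimension $k=|\cD|$ and rate $R=k/N$. For $a\in(0,\frac{1}{2})$, the
code is \emph{$a$-balanced} if
\[
[0,aq]^{n}\cap\mathbb{Z}^{n}\subseteq\cD\subseteq[0,(1-a)q]^{n}.
\]
\end{defn}

Throughout, $n\geq2$ and $a$ are fixed, $q$ is sufficiently large, and
implied constants depend only on $n$ and $a$. Ranks do not change under
field extension, so we assume that $\F$ is algebraically closed. The
space of polynomials of total degree at most $j$ is denoted by
$\cP_{j}$.

\begin{lem}
\label{lem:stable} For every decreasing $\cD$ and $A\subseteq\Omega$, we
have $\rk(A)\geq R|A|$. If $\cD\subseteq[0,(1-a)q]^{n}$, then
\begin{equation}
\rk(A)\geq R|A|\left(1+(a/2)^{n}(1-|A|/N)\right).\label{eq:stable}
\end{equation}
\end{lem}
\begin{IEEEproof}
The standard monomials of the vanishing ideal of $A$, for any monomial
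order, have exponents in a decreasing set
$\mathcal{S}\subseteq\{0,\ldots,q-1\}^{n}$ of size $|A|$. They are
independent on $A$, so $\rk(A)\geq|\mathcal{S}\cap\cD|$. Harris'
inequality says that decreasing subsets of a box are non-negatively
correlated, and this gives the first claim.

For the second, let $b=\lfloor(1-a)q\rfloor+1$ and let $U$ be uniform on
$\{0,\ldots,b-1\}^{n}$. Harris' inequality in this smaller box gives
$|\mathcal{S}\cap\cD|\geq k\Pr(U\in\mathcal{S})$. Form $V\geq U$ by
replacing each coordinate, independently with probability
$1-b/q\geq a/2$, by a uniform element of $\{b,\ldots,q-1\}$. Then, $V$
is uniform on the full box. With $x=|A|/N$, the event that all
coordinates are replaced shows that
\[
\Pr(U\in\mathcal{S})-x=\Pr(U\in\mathcal{S},V\notin\mathcal{S})
\geq(a/2)^{n}x(1-x).
\]
This implies~\eqref{eq:stable}.
\end{IEEEproof}

We record two consequences. Taking $\cD$ to be the cube of side $j/n$
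gives
\begin{equation}
\dim\cP_{j}|_{A}\geq\left(\frac{j}{nq}\right)^{n}|A|,\qquad
1\leq j\leq q.\label{eq:closure}
\end{equation}
Also, an $a$-balanced code has $R\geq a^{n}$ and minimum distance at
least $a^{n}N$. With $\lambda\triangleq(a/2)^{n}a^{2n}$, it follows that
\begin{equation}
\rk(A)\geq(R+\lambda)|A|\quad\text{whenever }\rk(A)<k.\label{eq:margin}
\end{equation}

For a space $\cB$ of functions on $\Omega$, let $\cB\cC$ be the span of
the coordinatewise products. Raising one exponent adds at most one
element to each line of $\cD$. Hence, for a decreasing $\cD$,
\begin{equation}
\dim(\cP_{j}\cC)-\dim\cC\leq njq^{n-1}.\label{eq:growth}
\end{equation}
The next two lemmas turn small growth into small overhead. They hold for
all linear codes.

\begin{lem}
\label{lem:budget} Let $F_{0}\subset\cdots\subset F_{m}$ be flats with
$\rk(F_{i})=\rk(F_{i-1})+1$ and let $K_{i}=F_{i}\setminus F_{i-1}$. If
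$\cB$ contains the constants, then
\[
\sum_{i=1}^{m}\left(\dim\cB|_{K_{i}}-1\right)\leq\dim(\cB\cC)-\dim\cC.
\]
\end{lem}
\begin{IEEEproof}
All terms are non-negative, so we may extend the chain until
$m=\dim\cC$. Choose $c_{i}\in\cC$ that vanishes on $F_{i-1}$ but not on
$F_{i}$. It is non-zero at every point of $K_{i}$, because any such
point and $F_{i-1}$ determine $F_{i}$. Thus, $c_{i}\cB$ vanishes on
$F_{i-1}$ and has dimension $\dim\cB|_{K_{i}}$ on $K_{i}$. By
triangularity, these dimensions sum to at most $\dim(\cB\cC)$.
\end{IEEEproof}

\begin{lem}
\label{lem:first} Suppose that $\cB$ contains the constants and
separates the points of $\Omega$, and let $L=\dim(\cB\cC)-\dim\cC$. If
$t<\theta N$ and $\rk(A)\geq\theta|A|$ for all $A$ of rank at most $t$,
then
\[
\expt\nul(S_{t})\leq\frac{Lt}{\theta N-t}.
\]
\end{lem}
\begin{IEEEproof}
Fix $1\leq s\leq t$ and let $S=S_{s}$. Let $I$ be the set of $y\in S$
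with $K_{y}(S)=\{y\}$, and let $p_{s}$ be the number of $y\in S$ with
$|K_{y}(S)|\geq2$. The set $A=\cl(S)\setminus I$ lies in
$\cl(S\setminus I)$. Hence, $\rk(A)\leq|\cyc(S)|+p_{s}$, while
$|A|=|\cyc(S)|+p_{s}+|G(S)|$. The hypothesis gives
\[
\theta|G(S)|\leq(1-\theta)(|\cyc(S)|+p_{s}),
\]
and~\eqref{eq:exch} then gives $\expt p_{s}\geq(\theta N-s)g_{s}$.

Now, $\expt p_{s}/s$ is the probability that step $s$ adds at least two
points to the closure. By Lemma~\ref{lem:budget}, there are at most $L$
such steps. Summing over $s$ and using $g_{0}=0$ completes the proof.
\end{IEEEproof}

For a balanced code, Lemma~\ref{lem:first} with $\cB=\cP_{1}$,
$t=k-1$, and $\theta=R+\lambda$ already gives
$\expt\nul(S_{k})=O(q^{n-1})$. This is $O(\sqrt{N})$ when $n=2$. Most of
our work goes into saving another factor of nearly $q$.

\begin{lem}
\label{lem:key} Every $a$-balanced code satisfies
\[
\expt\nul(S_{k})=O(q^{n-2}\ln^{7}q).
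\]
\end{lem}
\begin{IEEEproof}
See Section~\ref{subsec:proof}.
\end{IEEEproof}

The main result of this paper now follows.

\begin{thm}
\label{thm:main} For $n\geq2$ and $a\in(0,\frac{1}{2})$, there is a
constant $C$ such that every $a$-balanced code, over any field and on
any grid, satisfies
\[
\expt[\tau]\leq k+Cq^{n-2}\ln^{7}q.
\]
\end{thm}
\begin{IEEEproof}
After $k$ samples, the rank is $k-\nul(S_{k})$. Until it reaches $k$, at
least $a^{n}N$ points lie outside the closure. So each further sample
raises the rank with probability at least $a^{n}$, and
$\expt[\tau-k]\leq a^{-n}\expt\nul(S_{k})$.
\end{IEEEproof}

\begin{cor}
Fix $\epsilon,\eta\in(0,1)$. There is a constant $C'$, depending also on
$\epsilon$ and $\eta$, such that every $a$-balanced code with $q$ large
and
\[
R\leq R^{*}-C'q^{-2}\ln^{7}q
\]
fails with probability at most $\eta$ at erasure probability $\epsilon$.
Since $q^{-2}=N^{-2/n}$, these codes achieve the dispersion for $n\leq3$
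and have scaling exponent $2$ for $n\leq4$.
\end{cor}
\begin{IEEEproof}
Let $\Theta=q^{n-2}\ln^{7}q$. The number $B$ of received symbols is
binomial and independent of $\tau$, and decoding fails when $B<\tau$.
Each value of $B$ has probability $O(N^{-1/2})$, so
\[
\Pr(B<\tau)\leq\Pr(B<k)+O(\Theta/\sqrt{N}).
\]
For $n\leq3$, we have $\Theta=o(\sqrt{N})$. By the Berry--Esseen
theorem, taking $k\leq NR^{*}-C'\Theta$ with $C'$ large makes this at
most $\eta$. For $n\geq4$, we have $\Theta/\sqrt{N}\to\infty$. In that
case, Markov's inequality gives $\Pr(\tau>k+2C\Theta/\eta)\leq\eta/2$
and Chebyshev's inequality gives $\Pr(B<NR^{*}-\Theta)\leq\eta/2$.
\end{IEEEproof}

\subsection{Examples}

Decreasing sets of every size exist between the two cubes. Hence, every
rate in $(0,1)$ can be matched to within $1/N$ if $a$ is small enough.
The following cases are the most familiar.

\begin{example}
If $\cD$ is a box, then the code is a product of RS codes. Consider two
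factors of rate $\frac{1}{2}$, as used for data-availability
sampling~\cite{ASB}. In the worst case, about $\frac{3}{4}N$ symbols are
needed. Alternating row and column decoding needs about $\frac{1}{2}N$
random symbols. Theorem~\ref{thm:main} shows that
$\frac{1}{4}N+O(\ln^{7}N)$ random symbols suffice on average.
\end{example}

\begin{example}
If $\Omega=\F_{q}^{n}$ and $\cD$ consists of the exponents of total
degree at most $rq$, for a fixed $r\in(0,1)$, then the code is a $q$-ary
RM code. Its expected overhead is polylogarithmic for $n=2$ and at most
$N^{1/3+o(1)}$ for $n=3$.
\end{example}

\begin{example}
Take $\F=\mathbb{R}$ and $\Omega=\{1,\ldots,q\}^{2}$. A real polynomial
of degree at most $q/2$ is determined by its values at randomly chosen
grid points once their number exceeds the number of coefficients by
$O(\ln^{7}q)$ on average.
\end{example}

\section{Polynomial Codes over Large Alphabets}

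\subsection{Intuitive Approach}

We first describe the idea of the proof of Lemma~\ref{lem:key}. Nothing
in this subsection is used later.

Suppose that many symbols are recovered before time $k$.
By~\eqref{eq:margin}, a constant fraction of them must be recovered only
barely, in the sense that they lie in some $K_{y}(S)$. If these sets
have about $q^{2}$ points or more, then the closure grows so quickly
that the transition ends within about $N/q^{2}$ steps. If they are
smaller, then Lemma~\ref{lem:budget} shows that polynomials of low
degree cannot separate their points. This forces them to lie on curves.

Thus, the grid would be covered by curves that have received just enough
samples. But the number of samples on a curve fluctuates. For each curve
with just enough, there should be many that are only a few samples
short. There is no room for all of these to be disjoint. They must cross
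each other, and then completing one of them helps to complete the
others. The resulting chain reaction recovers about $q^{2}$ symbols per
added sample, and we are back in the first case.

\subsection{Rigorous Approach}

From now on, $\cC$ is $a$-balanced. We begin with two structural facts
whose proofs are in the appendices.

\begin{lem}
\label{lem:short} There is a constant $\alpha\in(0,1)$ such that $S_{k}$
contains a circuit of size at most $\alpha N$ with probability
$e^{-\Omega(q)}$.
\end{lem}

Combining this with~\eqref{eq:exch} and Markov's inequality gives
\begin{equation}
\Pr(S_{t}\text{ is dependent})\leq g_{t}/\alpha+e^{-\Omega(q)},\quad
t\leq k.\label{eq:dep}
\end{equation}
Next, we fix the constants
\begin{gather*}
\kappa=\frac{\alpha\lambda}{36n^{2}},\qquad\delta=\frac{\kappa}{3},
\qquad\zeta=\frac{\delta}{8},\\
\beta=\frac{1}{2}\left(\frac{\zeta}{n}\right)^{n},\qquad
m=\left\lceil\frac{288}{\delta^{2}\alpha\lambda}\right\rceil.
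\end{gather*}
With $\ell=\ln q$, we also set
\[
\sigma=\lfloor q^{2}/\ell^{6}\rfloor,\qquad\rho=\lceil N/\sigma\rceil,
\qquad J=\lceil12\ln N/\delta\rceil.
\]

A \emph{curve} $X$ means an irreducible algebraic curve in $\F^{n}$, and
$e_{X}$ denotes its degree. By B\'ezout's inequality~\cite{Fulton}, $X$
meets a different curve $X'$ in at most $e_{X}e_{X'}$ points. It meets a
hypersurface of degree $h$ that does not contain it in at most $e_{X}h$
points. In particular, $|X\cap\Omega|\leq e_{X}q$.

\begin{lem}
\label{lem:curve} Let $K\subseteq\Omega$ with $|K|\leq\sigma+1$ and let
$x\in K$. Either some polynomial of degree at most $2n\kappa q$ vanishes
on $K-x$ but not at $x$, or $x$ lies on a curve $X$ with
$|K\cap X|\geq\delta e_{X}q$.
\end{lem}

Let $\cX$ be the set of curves with $e_{X}\leq(\sigma+1)/(\delta q)$ and
$|X\cap\Omega|\geq\delta e_{X}q$. It contains every curve that can arise
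in Lemma~\ref{lem:curve}, and its members have degree $O(q/\ell^{6})$.

We say that $S$ is \emph{calm} if
\[
|\cl(S\cup Y)\setminus\cl(S\setminus Y')|\leq\beta N
\]
for all sets $Y$ and $Y'$ of size at most $\rho$.

\begin{lem}
\label{lem:calm} We have
$\sum_{t<k}\Pr(S_{t}\text{ is not calm})=O(\rho\ell)$.
\end{lem}
\begin{IEEEproof}
Let $\Delta$ be a large constant multiple of $\rho\ell$. Suppose that,
at some time, a set $U$ contains all but at most $\rho$ of the points
drawn so far and a set $V$ has rank at most $\rho$ over $U$. Add the
next $\Delta$ points to $U$, omitting those drawn at $\rho$ or fewer
prescribed times. While $|V\setminus\cl(U)|>\beta N/4$, each added point
falls in $V\setminus\cl(U)$ with probability at least $\beta/5$. This
lowers the rank of $V$ over $U$, so it can happen at most $\rho$ times.
By the Chernoff bound, we end with $|V\setminus\cl(U)|\leq\beta N/4$
except with probability $N^{-3\rho-2}$.

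For $\Delta\leq t<k$, we apply this twice. First, take $U=S_{t}$ and
$V=\cl(S_{t}\cup Y)$. Second, take $U=S_{t-\Delta}\setminus Y'$ and
$V=\cl(S_{t-\Delta})$, and omit the times at which the other points of
$Y'$ are drawn. There are at most $(N+1)^{2\rho}$ choices in each case.
Thus, except with probability $1/N$, all $Y$ and $Y'$ satisfy
\[
|\cl(S_{t}\cup Y)\setminus\cl(S_{t}\setminus Y')|\leq\beta N/2+\Gamma_{t},
\]
where $\Gamma_{t}=|\cl(S_{t+\Delta})\setminus\cl(S_{t-\Delta})|$. Since
$\sum_{t}\Gamma_{t}\leq2\Delta N$, at most $4\Delta/\beta$ values of $t$
have $\Gamma_{t}>\beta N/2$.
\end{IEEEproof}

\begin{lem}
\label{lem:lip} If $S$ is calm, then there is a hypersurface $H(S)$ of
degree at most $\zeta q$ such that, for all $Y$ and $Y'$,
\begin{equation}
\left|\cl(S\cup Y)\setminus\big(\cl(S\setminus Y')\cup H(S)\big)\right|
\leq\sigma(|Y|+|Y'|).\label{eq:lip}
\end{equation}
\end{lem}
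\begin{IEEEproof}
Let $Y^{+}$ maximize $|\cl(S\cup Y)|-\sigma|Y|$ and let $Y^{-}$ minimize
$|\cl(S\setminus Y')|+\sigma|Y'|$. Both have size at most $\rho$. So
$E=\cl(S\cup Y^{+})\setminus\cl(S\setminus Y^{-})$ has at most $\beta N$
points. Comparing with $Y^{+}\cup Y$ and $Y^{-}\cup Y'$ gives
\begin{align*}
|\cl(S\cup Y)\setminus\cl(S\cup Y^{+})| & \leq\sigma|Y|,\\
|\cl(S\setminus Y^{-})\setminus\cl(S\setminus Y')| & \leq\sigma|Y'|.
\end{align*}
Hence, \eqref{eq:lip} holds with $E$ in place of $H(S)$. Since
$\dim\cP_{\lfloor\zeta q\rfloor}>\beta N$, some non-zero polynomial of
degree at most $\zeta q$ vanishes on $E$.
\end{IEEEproof}

We fix one such $H(S)$ for each calm $S$. By the Schwartz--Zippel lemma,
it contains at most $\zeta N$ grid points.

\begin{defn}
A curve $X\in\cX$ is \emph{primed} at $U\subseteq\Omega$ if some set
$W_{X}\subseteq(X\cap\Omega)\setminus\cl(U)$ has at least
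$\delta e_{X}q/2$ points and rank at most $mJ$ over $U$. For each $U$,
fix one $W_{X}$ for every primed curve. Then, repeatedly remove a primed
curve $X$ for which at least $\delta e_{X}q/4$ points of $W_{X}$ lie in
no other remaining set $W_{X'}$, breaking ties by a fixed rule. The
removed curves are called \emph{loose} at $U$.
\end{defn}

The sets of points that justify the removals are disjoint. Therefore,
every $U$ satisfies
\begin{equation}
\sum_{X\text{ loose at }U}e_{X}q\leq\frac{4N}{\delta}.\label{eq:loose}
\end{equation}
The next lemma is the chain reaction.

\begin{lem}
\label{lem:web} Let $S$ be calm and let $U\subseteq S$ with
$|S\setminus U|\leq mJ+1$. Every curve that is primed at $U$ and not
contained in $H(S)$ is loose at $U$.
\end{lem}
\begin{IEEEproof}
Write $H=H(S)$ and consider only primed curves not contained in $H$.
Each has at most $\delta e_{X}q/8$ points on $H$. Given a family of such
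curves, say that a point of $W_{X}\setminus H$ is \emph{shared} if it
lies in $W_{X'}$ for another member $X'$. A non-empty family is a
\emph{web} if every member has at least $\delta e_{X}q/8$ shared points.
If the lemma fails, then the curves that are not loose form a web.

Take a web that is minimal under inclusion. Let $D$ be its total degree
and let $V$ be the set of grid points on its curves. B\'ezout's
inequality gives $\delta e_{X}q/8\leq e_{X}D$, so $D\geq\delta q/8$.
Delete any one member, which has degree at most $D/2$. By minimality,
the rest can be deleted one at a time so that each has fewer than
$\delta e_{X}q/8$ shared points at its turn. Each then has at least
$\delta e_{X}q/4$ points that belong to no later set $W_{X'}$. Hence,
\begin{equation}
|V|\geq\delta qD/8.\label{eq:V}
\end{equation}

Now, we enlarge $U$ in rounds. In each round, select every member $X'$
independently with probability $e_{X'}/q$. For each selected $X'$, add
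at most $mJ$ points so that $W_{X'}$ enters the closure. Suppose that at
least $\delta e_{X}q/16$ shared points of $W_{X}$ are still outside the
closure. The other members that share them have total degree at least
$\delta q/16$. With probability at least $1-e^{-\delta/16}$, one of them
is selected and the rank of $W_{X}$ over the current set drops. It can
drop at most $mJ=O(\ell)$ times, and~\eqref{eq:V} shows that there are
$O(N)$ members. So $O(\ell)$ rounds suffice, with probability at least
$\frac{3}{4}$, to put $\delta e_{X}q/16$ shared points of every member
in the closure. The expected number of added points is $O(\ell^{2}D/q)$.

Thus, there is a set $Y$ of size $O(\ell^{2}D/q)$ such that
\[
V'=\cl(U\cup Y)\setminus(\cl(U)\cup H)
\]
contains at least $\delta e_{X}q/16$ points of every member $X$. A
polynomial of degree at most $\delta q/17$ that vanishes on $V'$ must
vanish on every member, and hence on $V$. By~\eqref{eq:closure}
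and~\eqref{eq:V}, we get $|V'|=\Omega(qD)$. On the other hand,
\eqref{eq:lip} and $D=\Omega(q)$ give
\[
|V'|\leq\sigma(|Y|+mJ+1)=O(qD/\ell^{4}).
\]
This is a contradiction for large $q$.
\end{IEEEproof}

Finally, we need to shift the number of samples on a curve. Say that $S$
is \emph{even} if every $X\in\cX$ satisfies
\[
\left|\frac{|S\cap X|}{|\Omega\cap X|}-\frac{|S|}{N}\right|\leq\ell^{-2}.
\]
Fix $X\in\cX$, $k/2\leq t<k$, and $j\leq mJ$. In the \emph{deletion}
experiment, $S$ is a uniform $t$-set and $j$ uniform points of $S\cap X$
are deleted one at a time, leaving $U$. In the \emph{insertion}
experiment, $U$ is a uniform $(t-j)$-set and $j$ uniform new points of
$\Omega\cap X$ are inserted one at a time, giving $S$. An experiment
stops if it runs out of points. We identify outcomes by reversing the
order of the $j$ points.

\begin{lem}
\label{lem:shift} The set $S_{t}$ is even except with probability $1/N$.
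An outcome in which $S$ is even is at most twice as likely under
deletion as under insertion.
\end{lem}
\begin{IEEEproof}
A curve in $\cX$ of degree $e$ is determined by any $e^{2}+1$ of its
grid points. So there are at most
$N^{e^{2}+1}=\exp(O(eq/\ell^{5}))$ such curves. By Hoeffding's
inequality, each violates evenness with probability at most
$2\exp(-2\delta eq/\ell^{4})$. This proves the first claim.

For the second, let $M=|\Omega\cap X|$ and $i=|S\cap X|$. The ratio of
the two probabilities is
\[
\prod_{u=0}^{j-1}\frac{t-u}{N-t+j-u}\cdot\frac{M-i+j-u}{i-u}.
\]
Since $t/N$ is bounded away from $0$ and $1$, each factor is
$1+O(\ell^{-2})$. There are only $O(\ell)$ factors.
\end{IEEEproof}

\subsection{Proof of Lemma~\ref{lem:key}}
\label{subsec:proof}

For $|S|<k$, define
\[
Z(S)\triangleq\cl(\cyc(S)),\qquad T(S)\triangleq G(S)\setminus Z(S).
\]
We will bound $|T(S_{t})|$ from below and from above. In this
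subsection, $\sum'_{t}$ denotes a sum over $k/2\leq t<k$, and
\[
\Pi\triangleq\sum_{t<k}\Pr(S_{t}\text{ is dependent}).
\]

For the lower bound, $Z(S)$ has rank at most $|\cyc(S)|$ and size
$|\cyc(S)|+|G(S)|-|T(S)|$. With $R'=R+\lambda$, \eqref{eq:margin} gives
\[
R'(|G(S)|-|T(S)|)\leq(1-R')|\cyc(S)|.
\]
Taking expectations and using~\eqref{eq:exch}, we find that
\begin{equation}
\expt|T(S_{t})|\geq(R'N-t)g_{t}\geq\lambda Ng_{t}.\label{eq:lower}
\end{equation}

For the upper bound, call $S$ \emph{good} if it is calm and even and
$\nul(S)>mJ$. The nullity increases whenever $x_{t+1}\in G(S_{t})$.
Hence,
\[
\sum_{t<k}\expt\left[|G(S_{t})|\,;\,\nul(S_{t})\leq mJ\right]\leq N(mJ+1).
\]
Together with Lemmas~\ref{lem:calm} and~\ref{lem:shift}, this shows that
\begin{equation}
\sideset{}{'}\sum_{t}\expt\left[|T(S_{t})|\,;\,S_{t}\text{ not good}\right]
=O(N\rho\ell).\label{eq:bad}
\end{equation}

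Now, let $S$ be good. Say that $X\in\cX$ is \emph{exposed} if
$X\not\subseteq H(S)$ and $|K_{y}(S)\cap X|\geq\delta e_{X}q$ for some
$y\in S$. List the points of $S\setminus\cyc(S)$ as
$y_{1},y_{2},\ldots$, and define
\[
F_{i}=\cl(\cyc(S)\cup\{y_{1},\ldots,y_{i}\}),\quad
K_{i}=F_{i}\setminus F_{i-1}.
\]
The sets $K_{i}-y_{i}$ partition $T(S)$, and the exchange property gives
$K_{i}\subseteq K_{y_{i}}(S)$. By~\eqref{eq:lip}, we can apply
Lemma~\ref{lem:curve} to $(K_{i}\setminus H(S))\cup\{y_{i}\}$. Each
point $x\neq y_{i}$ of this set either lies on an exposed curve or has a
separating polynomial. These polynomials vanish at $y_{i}$, so they and
the constant $1$ are independent on $K_{i}$. By Lemma~\ref{lem:budget}
and~\eqref{eq:growth}, there are at most $2n^{2}\kappa N$ points of the
second kind in total. Thus,
\begin{equation}
|T(S)|\leq(\zeta+2n^{2}\kappa)N+\sum_{X\text{ exposed}}e_{X}q.
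\label{eq:split}
\end{equation}

It remains to count exposed curves. Suppose that $X$ is exposed because
of $y$, and delete $J$ random points of $S\cap X$ to obtain $U$. We say
that these $J$ points make a \emph{jump} if
\[
|X\cap(\cl(S)\setminus\cl(U))|\geq\delta e_{X}q/2.
\]

First, suppose that there is no jump. Then, $K_{y}(S)\cap\cl(U)$ has at
least $\delta e_{X}q/2$ points on $X$. This forces $y\in U$. The flat
$\cl(S-y)\cap\cl(U)$ contains $U-y$ and misses $y$, so it equals
$\cl(U-y)$. Hence, $K_{y}(S)\cap\cl(U)=K_{y}(U)$. This set has rank one
over $U-y$, so $X$ is primed at $U-y$. By Lemma~\ref{lem:web}, it is
loose at $U-y$. Moreover, none of the $J$ deleted points lies in
$K_{y}(U)$. Under insertion, given $U$ and $y$, this last event has
probability at most $(1-\delta/3)^{J}\leq N^{-4}$. Using
Lemma~\ref{lem:shift}, summing over $y$, and applying~\eqref{eq:loose},
we get
\begin{equation}
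\sum_{X}e_{X}q\,\Pr(S_{t}\text{ good},X\text{ exposed},\text{no jump})
\leq\frac{8}{\delta N^{2}}.\label{eq:nojump}
\end{equation}

Next, let $\pi_{t}(X)$ be the probability that $S_{t}$ is good, $X$ is
exposed, and there is a jump. On this event, fix $u\in\{1,\ldots,m\}$
and keep deleting until $uJ$ points are gone. The remaining set $U$ is
dependent because $\nul(S_{t})>mJ$. The jump shows that $X$ is primed at
$U$, so $X$ is loose at $U$ by Lemma~\ref{lem:web}. Viewed as an
insertion, the $u$-th block of $J$ points makes a jump. By
Lemma~\ref{lem:shift},
\begin{align*}
\sideset{}{'}\sum_{t}\pi_{t}(X)\leq2\sum_{s<k}\Pr( & S_{s}\text{ dependent},
X\text{ loose at }S_{s},\\
 & \text{block }u\text{ makes a jump}),
\end{align*}
where $m$ blocks of points of $X$ are inserted into $S_{s}$. Different
jumps recover disjoint subsets of $X\cap\Omega$, so at most $2/\delta$
blocks make a jump. Averaging over $u$ and applying~\eqref{eq:loose}
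gives
\begin{equation}
\sideset{}{'}\sum_{t}\sum_{X}e_{X}q\,\pi_{t}(X)\leq
\frac{16N}{\delta^{2}m}\,\Pi.\label{eq:jump}
\end{equation}

Good sets are dependent. Combining \eqref{eq:lower}--\eqref{eq:jump}, we
see that
\begin{align*}
\lambda\sideset{}{'}\sum_{t}g_{t} & \leq
\left(\zeta+2n^{2}\kappa+\frac{16}{\delta^{2}m}\right)\Pi+O(\rho\ell)\\
 & \stackrel{(a)}{\leq}\frac{\alpha\lambda}{6}\,\Pi+O(\rho\ell)\\
 & \stackrel{(b)}{\leq}\frac{\lambda}{6}\sum_{t<k}g_{t}+O(\rho\ell)\\
 & \stackrel{(c)}{\leq}\frac{\lambda}{2}\sideset{}{'}\sum_{t}g_{t}+O(\rho\ell),
\end{align*}
where $(a)$ is the choice of constants, $(b)$ follows
from~\eqref{eq:dep}, and $(c)$ holds because $g_{t}$ is non-decreasing.
Therefore,
\[
\expt\nul(S_{k})=\sum_{t<k}g_{t}=O(\rho\ell)=O(q^{n-2}\ell^{7}),
\]
which proves the lemma.

\section{Conclusion}

We have shown that balanced monomial codes of length $q^{n}$ have
expected overhead $O(q^{n-2}\ln^{7}q)$ on the erasure channel. For
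products of two RS codes and for bivariate RM codes, this matches the
rate of an ideal MDS code up to $O(\ln^{7}N/N)$. The argument depends on
the multiplicative structure of the code and does not depend on the
field or on the evaluation points.

Two questions remain. First, is the overhead polylogarithmic, or even
bounded, for every fixed $n$? Our proof stops at $q^{n-2}$ because it
analyzes the chain reaction only on curves, and one would need a version
for varieties of higher dimension. Second, can the growth of a code
under multiplication also be used to bound its gap to capacity on noisy
channels?

\appendices

\section{Proof of Lemma~\ref{lem:short}}

Let $b=\lfloor\gamma_{0}q\rfloor$ for a small constant $\gamma_{0}<a$.
Let $\cC_{0}$ be the code of the decreasing set
\[
\{u\geq0\,|\,u+(b,\ldots,b)\in\cD\}.
\]
It contains the constants and has rate at least $R-n\gamma_{0}$. Define
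$\cC_{j}=\cP_{j}\cC_{0}$, so that $\cC_{j}\subseteq\cC$ for $j\leq b$.
If $\gamma_{0}$ is small, then~\eqref{eq:stable} gives a constant
$\mu>0$ such that every set $A$ with $|A|\leq N/2$ has rank at least
$(R+4\mu)|A|$ in $\cC_{0}$.

Let $T_{1}\subseteq T_{2}$ and $T_{3}$ be random sets that contain each
point independently, with probabilities $p_{i}=R+i\mu$. We can couple
$S_{k}\subseteq T_{1}$ except with probability $e^{-\Omega(N)}$. A set
that is dependent in $\cC$ is dependent in $\cC_{b}$. So it suffices to
exclude short circuits of $\cC_{b}$ from $T_{1}$. Below, nullities and
circuits refer to $\cC_{b}$.

First, we bound the nullity inside a fixed set $V\subseteq\Omega$ with
$b\leq|V|\leq N/2$. For some $j<b$, we have
\[
\dim\cC_{j+1}|_{V}-\dim\cC_{j}|_{V}\leq|V|/b.
\]
Apply Lemma~\ref{lem:first} to $\cC_{j}|_{V}$ with $\cB=\cP_{1}$ and
$\theta=R+4\mu$. Since $|T_{3}\cap V|\leq(R+\frac{7}{2}\mu)|V|$ except
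with probability $e^{-\Omega(|V|)}$, we get
$\expt\nul(T_{3}\cap V)=O(|V|/q)$.

Let $\mathcal{E}$ be the event $\nul(T_{2}\cap V)\geq\nu$. Generate a
set $S$ with the law of $T_{2}\cap V$ given $\mathcal{E}$, one point at
a time, and let $\pi_{i}$ be the conditional probability of including
the $i$-th point. The chain rule and Pinsker's inequality give
\[
-\ln\Pr(\mathcal{E})\geq\sum_{i}2\,\expt(\pi_{i}-p_{2})^{2}
\geq2\mu\sum_{i}\expt(\pi_{i}-p_{3})^{+}.
\]
If $T_{3}$ is generated from the same uniform variables, then the last
sum equals $\expt|S\setminus T_{3}|$. Since
$\nul(S)\leq\nul(T_{3}\cap V)+|S\setminus T_{3}|$, it follows that
\begin{equation}
\Pr(\nul(T_{2}\cap V)\geq\nu)\leq e^{-2\mu\nu+O(|V|/q)}.\label{eq:ld}
\end{equation}

Next, we place each circuit in one of a few sets $V$. Let $Z$ be a
circuit of size $w$. Any $b+1$ points are independent, so $w>b$. The
stabilizer of a code $\mathcal{A}$ is
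$\{f\,|\,f\mathcal{A}\subseteq\mathcal{A}\}$. The dual of
$\cC_{b}|_{Z}$ is spanned by one word of full support, so the stabilizer
of $\cC_{b}|_{Z}$ consists of the constants. The same holds for
$\cP_{j}|_{Z}$ with $j\leq b$, because $\cC_{b}=\cP_{j}\cC_{b-j}$.

The Kneser theorem of~\cite{MZ} states that, for codes $\mathcal{A}$ and
$\mathcal{A}'$ of full support, $\dim(\mathcal{A}\mathcal{A}')$ is at
least $\dim\mathcal{A}+\dim\mathcal{A}'$ minus the dimension of the
stabilizer of $\mathcal{A}\mathcal{A}'$. Hence, $h(j)=\dim\cP_{j}|_{Z}$
satisfies $h(i+j)\geq h(i)+h(j)-1$ for $i+j\leq b$. Since $h(b)\leq w$,
this gives
\[
h(j)\leq h_{j}\triangleq3jw/b,\qquad1\leq j\leq b.
\]

Let $V_{j}\supseteq Z$ be the closure of $Z$ in the code $\cP_{j}$.
By~\eqref{eq:closure}, $|V_{j}|\leq(nq/j)^{n}h_{j}$. The set $V_{1}$ is
determined by at most $n+1$ points of $\Omega$, and $V_{2j}$ is
determined by at most $h_{2j}$ points of $V_{j}$. Fix a small constant
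$\gamma<\gamma_{0}$ and let $V=V_{j}$ for the largest power of two
$j\leq\gamma q$. Then, $|V|\leq\gamma^{-n}w$. For given $w$, the
logarithm of the number of possible sets $V$ is at most
\[
O(\ln N)+\sum_{2^{i}\leq\gamma q}
O\!\left(\frac{2^{i}w}{q}\ln\frac{q}{2^{i}}\right)
=O\!\left(w\gamma\ln\frac{1}{\gamma}\right),
\]
where the implied constants do not depend on $\gamma$.

Set $\alpha=\gamma^{n}/2$, so that $|V|\leq N/2$ for $w\leq\alpha N$,
and take $\nu=\sqrt{\gamma}\,w$. If $\gamma$ is small,
then~\eqref{eq:ld} shows that all these sets satisfy
$\nul(T_{2}\cap V)<\nu$, except with probability $e^{-\Omega(w)}$. In a
set of nullity less than $\nu$, the dual word of a circuit is determined
up to scaling by fewer than $\nu$ of its zeros. So $T_{2}\cap V$ then
contains at most
\[
(e\gamma^{-n}w/\nu)^{\nu}=\exp\left(O\big(w\sqrt{\gamma}\ln(1/\gamma)\big)\right)
\]
circuits. Given $T_{2}$, each one of size $w$ lies in $T_{1}$ with
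probability $(p_{1}/p_{2})^{w}$. For small $\gamma$, the union bound
over circuits and sets $V$ is $e^{-\Omega(w)}$. Summing over $w>b$
completes the proof.

\section{Proof of Lemma~\ref{lem:curve}}

Let $j=\lfloor\kappa q\rfloor$, so that $|K|<\binom{j+2}{2}$. Let
$V\subseteq\F^{n}$ be the common zero set of the polynomials in
$\cP_{2j}$ that vanish on $K$. Since $\dim\cP_{2j}|_{V}\leq|K|$, no
component of $V$ has dimension two or more.

Suppose that $x$ lies on a curve $X\subseteq V$ of degree $e$ and that
$|K\cap X|<ej/2$. A generic linear projection $\pi$ to the plane maps
$X$ birationally to a curve $X'$ of degree $e$ and maps $K\setminus X$
outside $X'$. Plane polynomials of degree at most $j$ have dimension at
least $ej/2$ on $X'$ if $e\leq j$, and $\binom{j+2}{2}$ otherwise. So
one of them, say $f$, vanishes on $\pi(K\cap X)$ but not on $X'$. There
is also a non-zero plane polynomial $f'$ of degree at most $j$ that
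vanishes on $\pi(K\setminus X)$. After dividing out the equation of $X'$
as often as possible, we may assume that $f'$ does not vanish on $X'$.
Then, $(ff')\circ\pi\in\cP_{2j}$ vanishes on $K$ but not on $X$, which
is impossible. Thus, $|K\cap X|\geq ej/2\geq\delta eq$.

Otherwise, $x$ is an isolated point of $V$. Then, $x$ is an isolated
common zero of $n$ generic polynomials $f_{1},\ldots,f_{n}\in\cP_{2j}$
that vanish on $K$. Write
\[
f_{i}(u)-f_{i}(v)=\sum_{l=1}^{n}a_{il}(u,v)(u_{l}-v_{l}),
\]
where $\deg a_{il}<2j$, and let $B(u,v)=\det(a_{il})$. Let $\Lambda$ be
the local ring at $x$, in the variables $v$, modulo
$f_{1},\ldots,f_{n}$. By Wiebe's theorem~\cite[Sec.~2.3]{BH}, the
determinant $B(x,v)$ generates the socle of $\Lambda$. In particular, it
is non-zero in $\Lambda$.

If $z\neq x$ is another common zero, then Cramer's rule gives
$B(z,v)(z_{l}-v_{l})=0$ in $\Lambda$ for all $l$. Some $z_{l}-v_{l}$ is
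a unit, so $B(z,v)=0$ in $\Lambda$. Choose a linear functional $\varphi$
on $\Lambda$ with $\varphi(B(x,\cdot))\neq0$. Then,
$u\mapsto\varphi(B(u,\cdot))$ is a polynomial of degree at most $2nj$
that vanishes on $K-x$ but not at $x$.

\end{document}
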